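\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The strong maximal function over general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$. We study maximal averages over a hypersurface
$S\subset\R^d$ whose coordinates are dilated independently.
The maximal operator is bounded on $L^p$ for $p>2$ when $S$ belongs to
an open dense set of closed hypersurfaces, and when $S$ is closed and
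analytic with nonvanishing Gaussian curvature. In $\R^3$ this range is
sharp. For generic closed $S$ the critical exponent is
$1+2/d+O(d^{-3/2})$. For large $d$ it is exactly $(d+1)/(d-1)$ for
generic graphs whose normals avoid the coordinate hyperplanes.
Curvature alone gives no bound: there are smooth convex hypersurfaces,
arbitrarily $C^2$-close to the sphere, for which the operator is
unbounded for every finite $p$. The proofs combine random slicing of
the parameter space, a bilinear estimate, and an incidence count.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge3$, $n=d-1$, and
\[
 p_d=\frac{d+1}{d-1},\qquad k=\lceil5\sqrt n\,\rceil,\qquad
 \D_t=\diag(t_1,\ldots,t_d).
\]
For a finite positive measure $\mu$ of compact support, put
\[
 M_\mu f(x)=\sup_{t\in(0,\infty)^d}
 \left|\int f(x+\D_ty)\,d\mu(y)\right|,
 \qquad f\in C_c^\infty(\R^d).
\]
A \emph{closed hypersurface} is a compact, connected, smoothly embedded
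hypersurface without boundary. We give the set of closed hypersurfaces
the $C^\infty$ topology, and write $M_S$ when $\mu$ is the surface
measure of $S$.

The first theorem requires neither convexity nor nonvanishing curvature.

\begin{theorem}\label{thm:generic}
Let $d\ge3$. For every closed hypersurface $S$, the operator $M_S$ is
unbounded on $L^p(\R^d)$ when $1\le p\le p_d$. For every $S$ in an open
dense set of closed hypersurfaces, it is bounded when
\[
 p>1+\frac{2}{\max\{2,n-k\}}.
\]
In particular, if $d=3$, then for these $S$ it is bounded if and only
if $p>2$.
\end{theorem}

For isotropic dilations of the sphere, the sharp range $p>d/(d-1)$ is
due to Stein \cite{St76} and, in the plane, to Bourgain \cite{Bo}.
Greenleaf \cite{Gr} extended Stein's theorem to hypersurfaces with
nonvanishing Gaussian curvature. Sogge and Stein \cite{SS} obtained a
bound for some finite $p$ when the curvature vanishes to finite order.

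For independent dilations of the sphere, J.~Lee, S.~Lee, and S.~Oh
proved boundedness for $p>4$ in the plane \cite{LLO1} and for $p>2p_d$
in higher dimensions \cite{LLO2}. Hickman and Zahl \cite{HZ} reached
$p>2$ for $d\ge3$ and conjectured the range $p>p_d$. The conjecture was
proved independently by Chen \cite{Ch} and by J.~B.~Lee, S.~Lee, and
J.~Oh \cite{LLO}. The latter paper also finds the sharp range
$p>\max\{p_d,r/n\}$ for the $\ell^r$ spheres, $2\le r<\infty$. Both
proofs reduce the phase to a sum of functions of one variable, which is
possible because the surface has the form $\sum_iF_i(y_i)=1$.
In the plane, general multiparameter families of curves are treated in
\cite{CGY,Za,CCG}. We know of no earlier bound for $M_S$ over general
hypersurfaces when $d\ge3$.

For analytic hypersurfaces no genericity is needed. The next result is
a multiparameter counterpart of the theorems of Sogge--Stein and
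Greenleaf.

\begin{theorem}\label{thm:analytic}
Let $d\ge3$ and let $S$ be a closed real-analytic hypersurface. Then
$M_S$ is bounded on $L^p(\R^d)$ for some $p<\infty$. If the Gaussian
curvature of $S$ does not vanish, then $M_S$ is bounded for every $p>2$.
\end{theorem}

In contrast with isotropic dilations, analyticity cannot be replaced by
smoothness, and the exponent $2$ cannot be lowered in any dimension.

\begin{theorem}\label{thm:examples}
Let $d\ge3$. Every $C^2$-neighborhood of the unit sphere contains closed
convex hypersurfaces of positive curvature of the following two kinds.
\begin{enumerate}[\rm(i)]
\item A smooth $S$ for which $M_S$ is unbounded on $L^p$ for all
$p<\infty$.
\item For each $1\le p<2$, an analytic $S$ for which $M_S$ is unbounded
on $L^p$.
\end{enumerate}
\end{theorem}

So the theorem for the sphere is unstable under $C^2$ perturbations.
Nevertheless, its exponent is the typical one in high dimensions.

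\begin{theorem}\label{thm:sharp}
There is $d_0$ such that the following holds for $d\ge d_0$. Let
$\Omega\subset\R^n$ be a closed ball and
\[
 \mathcal O=\{\varphi\in C^\infty(\Omega):
 \partial_1\varphi\cdots\partial_n\varphi\ne0\text{ on }\Omega\}.
\]
For every $\varphi$ in an open dense subset of $\mathcal O$, and every
nonzero smooth $\chi\ge0$ supported in the interior of $\Omega$, the
measure $\mu(f)=\int f(\omega,\varphi(\omega))\chi(\omega)\,d\omega$
has the property that $M_\mu$ is bounded on $L^p(\R^d)$ if and only if
$p>p_d$.
\end{theorem}

The proof gives a very large $d_0$, of order $10^8$, and we have not
tried to reduce it. We do not determine the exact exponent for generic
closed hypersurfaces when $d\ge4$. Theorem~\ref{thm:generic} locates it
within $O(d^{-3/2})$ of $p_d$.

We now describe the proofs. The surfaces $x+\D_tS$ form a family with
$2d$ parameters, and linearizing the supremum selects a measurable graph
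$x\mapsto(x,t(x))$ in the parameter space. The $TT^*$ kernel is large
when two selected surfaces have a degenerate tangency. For the sphere,
Hickman and Zahl \cite{HZ} avoid such pairs by restricting $x$ to
well-chosen lines. We instead slice the whole parameter space along
a subspace containing no degenerate direction. The selected graph may
be badly placed relative to this subspace, so we perturb the subspace at
random, as in Kaufman's proof \cite{Ka} of Marstrand's projection
theorem. This gives an $L^2$ bound with a logarithmic loss, and a power
gain when the slices have large dimension.

Following \cite{Bo,Za,HZ}, we remove the logarithm by interpolating with
a decay estimate for large $p$. We obtain that estimate from a bilinear
$L^2$ bound and a decomposition of Bourgain--Guth type \cite{BG}. No
decoupling or local smoothing theorem is used.

The $L^2$ bound misses $p_d$ because of the loss $k$. This loss matters
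only when a nearly full proportion of the selected surfaces passes
through each point of the test set. For Theorem~\ref{thm:sharp} we
exclude that situation by a two-ends reduction, in the spirit of Wolff
\cite{Wo}, and a count of K\H ov\'ari--S\'os--Tur\'an type; compare
\cite{KW}.

Section~\ref{sec:main} states three frequency-localized estimates and
interpolates them. They are proved in Sections~\ref{sec:slicing},
\ref{sec:bilinear}, and~\ref{sec:critical}.
Section~\ref{sec:conditions} verifies their hypotheses.
Section~\ref{sec:global} deduces the theorems and gives the
counterexamples.

\section{Frequency-localized estimates}\label{sec:main}

\subsection{Reduction to a small patch}

Fix $\varphi\in C_c^\infty(\R^n)$ and $u^0\in\R^n$. Throughout, $U$ is a
ball centered at $u^0$, and $Z=B\times I\subset\R^d\times\R^d$ is a
closed cube centered at $(0,\one)$, where $\one=(1,\ldots,1)$. Both are
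taken sufficiently small in terms of $\varphi$ and $u^0$.

Let $\psi_0\in C_c^\infty([-2,2])$ be real, even, and equal to one on
$[-1,1]$, and put $\psi(\eta)=\psi_0(\eta)-\psi_0(2\eta)$. Let
$P^{(i)}_\lambda$ be the multiplier $\psi(\xi_i/\lambda)$. For
$\lambda\ge2$, $\chi\in C_c^\infty(U)$, and $z=(x,t)\in Z$, define
\[
 T^\chi_\lambda f(z)=\int P^{(d)}_\lambda f
 \bigl(x+\D_t(\omega,\varphi(\omega))\bigr)\chi(\omega)\,d\omega,
 \qquad
 \mathcal M_\lambda f(x)=\sup_{t\in I}|T^\chi_\lambda f(x,t)|.
\]
Our goal is to prove that, for some $c>0$,
\begin{equation}\label{eq:decay}
 \|\mathcal M_\lambda f\|_{L^p(B)}\lesssim\lambda^{-c}\|f\|_p,
 \qquad\lambda\ge2.
\end{equation}

\begin{lemma}\label{lem:global}
Let $1<p<\infty$ and $\chi\ge0$, and let $\mu$ be the image of
$\chi\,d\omega$ on the graph of $\varphi$. If \eqref{eq:decay} holds,
then $M_\mu$ is bounded on $L^p(\R^d)$.
\end{lemma}

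\begin{proof}
Consider, for some $c>0$ and all integers $m\ge1$, the estimate
\begin{equation}\label{eq:coordinate}
 \left\|\sup_{t\in[1,2]^d}\Big|\int P^{(i)}_{2^m}f(\cdot+\D_ty)\,d\mu(y)
 \Big|\right\|_p\lesssim2^{-cm}\|f\|_p.
\end{equation}
We use two results from \cite{LLO}, both valid for $1<p<\infty$.
For a compactly supported measure with $C^1$ density on a $C^1$ graph
over the first $n$ coordinates, \eqref{eq:coordinate} for $i=d$ implies
\eqref{eq:coordinate} for every $i$ \cite[Lemma~2.1]{LLO}. For a finite
positive measure of compact support, \eqref{eq:coordinate} for every $i$
implies that $M_\mu$ is bounded on $L^p$ \cite[Proposition~6.1]{LLO}.
The opposite sign convention used there amounts to a reflection.

Outside a fixed ball, the convolution kernel of
$T^\chi_\lambda(\cdot,t)$ is $O(\lambda^{-1}(1+|y|)^{-d-1})$, uniformly
in $t$. Summing over translates of $B$ therefore extends
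\eqref{eq:decay} to $L^p(\R^d)$. Cover $[1,2]^d$ by finitely many sets
$\D_{t^0}I$. Composing $f$ with $\D_{t^0}$ reduces each of them to $I$
and replaces $\lambda$ by $t^0_d\lambda$. This gives
\eqref{eq:coordinate} for $i=d$.
\end{proof}

The translated and dilated surface is the graph of
\[
 \phi(z,u)=x_d+t_d\varphi(\omega),\qquad\omega_i=(u_i-x_i)/t_i.
\]
If $\tilde f$ is the Fourier transform of $f$ in the last variable, then
\begin{equation}\label{eq:rep}
 T^\chi_\lambda f(z)=\frac1{2\pi}\iint e^{i\eta\phi(z,u)}
 \psi(\eta/\lambda)\frac{\chi(\omega)}{t_1\cdots t_n}
 \tilde f(u,\eta)\,du\,d\eta.
\end{equation}
We also have the elementary bounds
\begin{equation}\label{eq:trivial}
 |T^\chi_\lambda f(z)|\lesssim\lambda\|\chi\|_\infty\|f\|_1,
 \qquad
 |T^\chi_\lambda f(z)|\lesssim\|\chi\|_1\|f\|_\infty.
\end{equation}
A \emph{cap of size $r$} is a function in $C_c^\infty(U)$, supported in
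a ball of radius $r$, whose derivatives of order $m$ are $O_m(r^{-m})$.

\subsection{Three geometric conditions}

With $y=(\omega,\varphi(\omega))$ and $\nu=(-\nabla\varphi(\omega),1)$,
put
\[
 \gamma(\omega)=(\nu_1,\ldots,\nu_d,\,y_1\nu_1,\ldots,y_d\nu_d),
 \qquad g_w=w\cdot\gamma\quad(w\in\R^{2d}).
\]
Differentiation gives
\begin{equation}\label{eq:velocity}
 \partial_z\phi(z,u)=\Theta(t)\gamma(\omega),
\end{equation}
where $\Theta(t)$ is diagonal with entries $1$ or $t_d/t_i$. Thus $g_w$
is the normal velocity of the surface when $z$ moves in the direction
$w$. Define
\[
 \Delta(\omega,\omega')=\det\bigl(\gamma(\omega),
 \partial_1\gamma(\omega),\ldots,\partial_n\gamma(\omega),
 \gamma(\omega'),\partial_1\gamma(\omega'),\ldots,
 \partial_n\gamma(\omega')\bigr).
\]
The first two conditions at $u^0$ are as follows, where $1\le j<d$.
\begin{itemize}
\item[$(\mathrm R_{j,\rho})$] There is a subspace $V\subset\R^{2d}$ of
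dimension $d+j$ such that each $w\in V\setminus\{0\}$ satisfies
$g_w(u^0)\ne0$, or $\nabla g_w(u^0)\ne0$, or
$\rank\nabla^2g_w(u^0)\ge\rho$.
\item[(F)] $\Delta$ does not vanish to infinite order at $(u^0,u^0)$.
\end{itemize}
Neither depends on the parametrization of the surface or on the
normalization of $\nu$.

For the third condition, use linear coordinates
$(c,b,a,s)\in\R\times\R^n\times\R^n\times\R$ for $w$ in which
\[
 g_w=c+b\cdot\nabla\varphi
 +\sum_{i=1}^na_i(\omega_i-u_i^0)\partial_i\varphi+s\varphi.
\]
Let $q$, $H$, and $\Xi$ be the first, second, and third derivatives of
$\varphi$ at $u^0$. Then
\begin{equation}\label{eq:jets}
\begin{aligned}
 \partial_ig_w(u^0)&=(Hb)_i+(a_i+s)q_i,\\
 \nabla^2g_w(u^0)&=\Xi(b,\cdot,\cdot)+\D_aH+H\D_a+sH.
\end{aligned}
\end{equation}
If every $q_i$ is nonzero, let $Q_b$ be this Hessian for $s=0$ and
$a_i=-(Hb)_i/q_i$. It depends linearly on $b$. We say that (G) holds if
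every $q_i$ is nonzero and the following hold.
\begin{itemize}
\item[(G1)] $Q_b\ne0$ for $b\ne0$.
\item[(G2)] $\dim\{b:Q_be=0\}\le k$ for each $e\in\R^n\setminus\{0\}$.
\item[(G3)] For each subspace $K\subset\R^n$ with $\dim K\ge n/3$, the
vectors $b$ for which the quadratic form $Q_b|_K$ has rank at most $n/4$
span a space of dimension at most $k$.
\end{itemize}

\subsection{The main estimates and interpolation}

Below, $E$ denotes a Borel set of finite measure.

\begin{proposition}\label{prop:L2}
Assume $(\mathrm R_{j,\rho})$ and put $\beta=\min\{j,\rho/2\}$. For
$\lambda^{-1/2}\le r\le1$ and any finite family $\mathcal C$ of caps of
size $r$,
\[
 \int_B\max_{\chi\in\mathcal C}\sup_{t\in I}
 |T^\chi_\lambda f(x,t)|^2\,dx
 \lesssim\lambda r^n(\lambda r^2)^{-\beta}(\log\lambda)\|f\|_2^2.
\]
The constant does not depend on the cardinality of $\mathcal C$.
\end{proposition}

\begin{proposition}\label{prop:decay}
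Assume {\rm(F)}. There are $c,C>0$ such that
\[
 |\{x\in B:\mathcal M_\lambda1_E(x)>C\lambda^{-c}\}|
 \lesssim\lambda^{-1/4}|E|.
\]
\end{proposition}

\begin{proposition}\label{prop:critical}
Let $d$ be sufficiently large. Assume {\rm(G)} and
$(\mathrm R_{j,n-k})$ for some $j\ge n/2$. Then, for all
$\epsilon,\tau>0$,
\[
 \tau^{p_d}|\{x\in B:\mathcal M_\lambda1_E(x)>\tau\}|
 \lesssim_\epsilon\lambda^\epsilon|E|.
\]
\end{proposition}

\begin{corollary}\label{cor:decay}
Estimate \eqref{eq:decay} holds for finite $p$ in each of these cases:
\begin{enumerate}[\rm(a)]
\item {\rm(F)} holds and $p$ is sufficiently large;
\item {\rm(F)} and $(\mathrm R_{1,2})$ hold and $p>2$;
\item $(\mathrm R_{j,\rho})$ holds, $\beta>1$, and $p>1+1/\beta$;
\item the hypotheses of Proposition~\ref{prop:critical} hold and $p>p_d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (F). Apply the first bound in \eqref{eq:trivial} when
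$\tau\le C\lambda^{-c}$, and Proposition~\ref{prop:decay} when
$C\lambda^{-c}<\tau\lesssim1$. For larger $\tau$ the level set is empty.
Hence
\[
 \tau^p|\{x\in B:\mathcal M_\lambda1_E>\tau\}|
 \lesssim\bigl(\lambda^{1-c(p-1)}+\lambda^{-1/4}\bigr)|E|.
\]
This is a restricted weak type bound with decay for all large $p$, and
Marcinkiewicz interpolation gives (a). Proposition~\ref{prop:L2} with
$r=1$ gives
\[
 \|\mathcal M_\lambda f\|_{L^2(B)}^2
 \lesssim\lambda^{1-\beta}(\log\lambda)\|f\|_2^2.
\]
Interpolating the case $\beta=1$ with (a) proves (b). If $\beta>1$,
interpolation with the $L^1$ bound gives the power
$\lambda^{1/p-\beta(1-1/p)}$ for $1<p\le2$, up to a logarithm.
Together with the $L^\infty$ bound, this proves (c). Finally, (d)
follows by interpolating Proposition~\ref{prop:critical} with (c).
\end{proof}

\section{$L^2$ estimates by random slicing}\label{sec:slicing}

We prove Proposition~\ref{prop:L2}. We use a standard form of stationary
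phase. Suppose that the derivatives of $G$ of orders at least two are
bounded, and that the $\rho$th singular value of $\nabla^2G$ is bounded
below on the support of a fixed bump function $b$. Then
\begin{equation}\label{eq:stationary}
 \left|\int e^{i\xi G(u)}b(u)\,du\right|\lesssim(1+|\xi|)^{-\rho/2},
\end{equation}
uniformly for $b$ in a bounded subset of $C_c^\infty$. To see this,
localize, freeze all but $\rho$ suitable coordinates, and square the
integral; see \cite[Chapter~VIII]{St93}.

Choose measurable selectors $t(x)\in I$ and $\chi_x\in\mathcal C$. Put
\[
 z(x)=(x,t(x)),\qquad Tf(x)=T^{\chi_x}_\lambda f(z(x)),\qquad
 \Lambda=\lambda r^2.
\]
It suffices to bound $T$ uniformly in these choices.

\subsection{The kernel in good directions}

Write $h=z(x)-z(x')$. By \eqref{eq:rep}, the kernel of $TT^*$ is
\[
 K(x,x')=\iint e^{i\eta|h|G(u)}\psi(\eta/\lambda)^2b(u)\,du\,d\eta,
 \qquad G=\frac{\phi(z(x),\cdot)-\phi(z(x'),\cdot)}{|h|}.
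\]
Here $b$ is a bump function at scale $r$, supported in the double $2U$
of $U$. In particular, $|K|\lesssim\lambda r^n$.

The functions $G$ are bounded in $C^\infty$. By \eqref{eq:velocity},
$G-g_{h/|h|}=O(\operatorname{diam}Z)$ in $C^2$. Condition
$(\mathrm R_{j,\rho})$ and compactness therefore give $c_1>0$ with the
following property. If $\dist(h,V)\le c_1|h|$, then one of $|G|$,
$|\nabla G|$, and the $\rho$th singular value of $\nabla^2G$ is at least
$c_1$ throughout $2U$. In the first case we integrate by parts in
$\eta$. In the second we integrate by parts in $u$. In the third we
rescale $u$ by $r$ and use \eqref{eq:stationary}. In every case,
\begin{equation}\label{eq:kernel}
 |K(x,x')|\lesssim\lambda r^n(1+\Lambda|h|)^{-\rho/2}
 \qquad\text{if }\dist(h,V)\le c_1|h|.
\end{equation}

\subsection{The slices}

Let $\Pi_0:\R^{2d}\to V^\perp\cong\R^{d-j}$ be the orthogonal
projection. Put $\Pi=\Pi_0+L$, where the entries of $L$ are independent
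and uniformly distributed in a fixed interval so small that
$\|L\|\le c_1/2$. Tile $\R^{d-j}$ by cubes $Q$ of diameter
$\Lambda^{-1}$, and let
\[
 B_Q=\{x\in B:\Pi z(x)\in Q\}.
\]
Only $O(\Lambda^{d-j})$ of these sets are nonempty. If $x,x'\in B_Q$,
then $|\Pi h|\le\Lambda^{-1}$. Hence either $\dist(h,V)\le c_1|h|$ or
$|h|\lesssim\Lambda^{-1}$. In both cases the bound in \eqref{eq:kernel}
holds. Thus, for $x\in B_Q$,
\[
 \int_{B_Q}|K(x,x')|\,dx'\lesssim\lambda r^nW_\Pi(x),\qquad
 W_\Pi(x)=\int_B
 \frac{1_{\{|\Pi h|\le\Lambda^{-1}\}}}{(1+\Lambda|h|)^{\rho/2}}\,dx'.
\]

For fixed $h\ne0$, the coordinates of $\Pi h$ are independent and have
densities $O(|h|^{-1})$. So the probability that
$|\Pi h|\le\Lambda^{-1}$ is $O((1+\Lambda|h|)^{-(d-j)})$. Since
$|h|\ge|x-x'|$,
\[
 \mathbb E\,W_\Pi(x)\lesssim
 \int_B(1+\Lambda|x-x'|)^{-\rho/2-(d-j)}\,dx'
 \lesssim\Lambda^{-(d-j)-\beta}\log\lambda.
\]
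Let $Y_\Pi$ be the set where
$W_\Pi\le C\Lambda^{-(d-j)-\beta}\log\lambda$. For large $C$, each
$x\in B$ belongs to $Y_\Pi$ with probability at least $1/2$. Schur's
test on each set $B_Q\cap Y_\Pi$ now gives
\begin{align*}
 \int_B|Tf|^2
 &\le2\,\mathbb E\sum_Q\int_{B_Q\cap Y_\Pi}|Tf|^2\\
 &\lesssim\Lambda^{d-j}\,\lambda r^n\Lambda^{-(d-j)-\beta}
 (\log\lambda)\|f\|_2^2.
\end{align*}
This proves Proposition~\ref{prop:L2}.

\section{Frequency decay from a bilinear estimate}\label{sec:bilinear}

The following is H\"ormander's $L^2$ estimate for a product of two
averages, with polynomial dependence on the lower bound for $\Delta$.

\begin{lemma}\label{lem:bilinear}
Let $\lambda^{-1}\le\kappa\le1$. Let $\chi_1,\chi_2$ be caps of size
comparable to $\kappa$ such that $|\Delta|\ge\kappa/2$ on
$\supp\chi_1\times\supp\chi_2$. Then, for some $C=C(d)$,
\[
 \Big\|\sup_{t\in I}|T^{\chi_1}_\lambda f\,T^{\chi_2}_\lambda f|
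 \Big\|_{L^2(B)}\lesssim\kappa^{-C}\lambda^{1-d/2}\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $\zeta=(u_1,\eta_1,u_2,\eta_2)\in\R^{2d}$. By \eqref{eq:rep}, the
product equals
\[
 \mathcal TF(z)=\int e^{i\lambda\Psi(z,\zeta)}b(z,\zeta)F(\zeta)\,d\zeta,
 \qquad\Psi=\eta_1\phi(z,u_1)+\eta_2\phi(z,u_2),
\]
where $F=\lambda^2\tilde f(u_1,\lambda\eta_1)\tilde f(u_2,\lambda\eta_2)$.
We have $\|F\|_2\lesssim\lambda\|f\|_2^2$ and
$|\partial^\alpha b|\lesssim\kappa^{-|\alpha|}$, and $|\eta_i|\asymp1$
on the support of $b$. By \eqref{eq:velocity}, on this support,
\[
 |\det\partial_z\partial_\zeta\Psi|\asymp|\Delta(\omega_1,\omega_2)|
 \gtrsim\kappa.
\]
So the least singular value of $\partial_z\partial_\zeta\Psi$ is
$\gtrsim\kappa$.

Insert a cutoff in $z$ equal to one on $Z$. Split $b$ into
$\kappa^{-O(1)}$ pieces supported in products of balls of radius
$c\kappa$, with $c$ small. On each piece, the function
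$\Psi(\cdot,\zeta)-\Psi(\cdot,\zeta')$ has gradient
$\gtrsim\kappa|\zeta-\zeta'|$, and all its derivatives are
$O(|\zeta-\zeta'|)$. Integration by parts in $z$ bounds the kernel of
the corresponding $\mathcal T^*\mathcal T$ by
$C(1+\lambda\kappa^2|\zeta-\zeta'|)^{-2d-1}$. Schur's test gives
\[
 \|\mathcal TF\|_{L^2(Z)}\lesssim\kappa^{-C}\lambda^{-d}\|F\|_2.
\]
For $\alpha\in\{0,1\}^d$, the operator
$\lambda^{-|\alpha|}\partial_t^\alpha\mathcal T$ has the same form,
because $\kappa\ge\lambda^{-1}$. The lemma follows from the Sobolev
inequality
\[
 \sup_I|G|\lesssim\lambda^{d/2}\sum_{\alpha\in\{0,1\}^d}
 \|\lambda^{-|\alpha|}\partial_t^\alpha G\|_{L^2(I)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By (F), some directional derivative of $\Delta$ of finite order is
bounded away from zero on $U\times U$. The one-dimensional sublevel set
estimate gives $0<c_2\le1$ such that
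\begin{equation}\label{eq:finite-type}
 |\{(\omega,\omega')\in U\times U:|\Delta|<\kappa\}|
 \lesssim\kappa^{2c_2},\qquad0<\kappa\le1.
\end{equation}
Write $\chi$ as a sum of $O(r^{-n})$ boundedly overlapping caps of size
$r=c\kappa$. Call two caps \emph{transversal} if $|\Delta|\ge\kappa$
somewhere on the product of their supports. For small $c$,
Lemma~\ref{lem:bilinear} applies to each transversal pair.

Fix $z$, and call a cap $\chi'$ \emph{large} if
$|T^{\chi'}_\lambda1_E(z)|\ge r^{n+1}$. The other caps contribute $O(r)$
in total. Suppose that no two large caps are transversal, and let $Y$ be
the union of their supports. Then $Y\times Y$ lies in the set in
\eqref{eq:finite-type}, so $|Y|\lesssim\kappa^{c_2}$. By
\eqref{eq:trivial}, $|T^\chi_\lambda1_E(z)|\le C\kappa^{c_2}$.

Consequently, if $\mathcal M_\lambda1_E(x)>C\kappa^{c_2}$, then
\[
 \sup_{t\in I}|T^{\chi_1}_\lambda1_E(x,t)\,T^{\chi_2}_\lambda1_E(x,t)|
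 \ge r^{2n+2}
\]
for one of the $O(r^{-2n})$ transversal pairs. By Chebyshev's inequality
in $L^1(B)$ and Lemma~\ref{lem:bilinear}, these $x$ form a set of measure
$O(\kappa^{-C'}\lambda^{1-d/2}|E|)$. Since $d\ge3$, it suffices to take
$\kappa=\lambda^{-1/(4C')}$.
\end{proof}

\section{The estimate at the critical exponent}\label{sec:critical}

In this section $n$ is large, (G) holds, and
\[
 l=\lceil n/100\rceil,\qquad J=d+l.
\]
We show that random points from two separated caps impose $J$
quantitatively independent constraints on $z$. As $t$ has only $d$
coordinates, $l$ of these constraints restrict $x$.

\subsection{A sublevel set estimate}

\begin{lemma}\label{lem:sublevel}
There are $r_0,c_0,C>0$ with the following property. Let
$\omega_1,\omega_2\in B(u^0,r_0)$ be distinct, put
$R=|\omega_1-\omega_2|$, and let $L\subset\R^{2d}$ be a subspace with
$\dim L<J$. Then, for at least one $i\in\{1,2\}$ and all $\sigma>0$,
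\[
 |\{\omega\in B(\omega_i,c_0R):\dist(\gamma(\omega),L)\le\sigma R^2\}|
 \le C\sigma^{3n/5}R^n.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $r_0,c_0\to0$ and
$C\to\infty$. We find a subsequence on which the estimate holds with
fixed constants. The index of the sequence is suppressed.

\medskip\noindent\emph{The limiting polynomials.}
For $w$ with $s=0$, put
\[
 G_w(\theta)=R^{-2}g_w(\omega_1+R\theta),
\]
and let $P_w$ be its quadratic Taylor polynomial at zero. By (G1) and
\eqref{eq:jets}, such a $w$ is determined by the $2$-jet of $g_w$ at
$u^0$. Hence $|w|\lesssim\|P_w\|$, where we use the Euclidean norm of
the coefficients.

Choose $w_1,\ldots,w_{n-l}\in L^\perp\cap\{s=0\}$ with the $P_{w_m}$
orthonormal. The $w_m$ are bounded, and $G_{w_m}-P_{w_m}=O(R)$ in
$C^\infty(B(0,2))$. Pass to a subsequence on which the $w_m$ converge,
$(\omega_2-\omega_1)/R\to e$, and $G_{w_m}\to P_m$. The $P_m$ span a
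space $\mathcal P$ of dimension $n-l$. Since
$\nabla g_{w_m}(\omega_1)=O(R)$, every element of $\mathcal P$ has
Hessian $Q_b$ for some $b$.

After rescaling, the set in the lemma lies in
\begin{equation}\label{eq:sublevel}
 \{|G_{w_m}|\lesssim\sigma\text{ for all }m\}.
\end{equation}
It suffices to show that this set has measure $O(\sigma^{3n/5})$ in a
fixed neighborhood of $0$ or of $e$. We may assume that $\sigma$ is
small.

For $\theta\in\{0,e\}$, let $A_\theta$ consist of those $P\in\mathcal P$
with $P(\theta)=0$ and $\nabla P(\theta)=0$. An element of $A_\theta$ is
determined by its vector $b$. On $A_0\cap A_e$ we have $Q_be=0$, so
$\dim(A_0\cap A_e)\le k$ by (G2). Fix $\theta\in\{0,e\}$ with
$\dim A_\theta\le(n-l+k)/2$.

\medskip\noindent\emph{First derivatives.}
If some $P\in\mathcal P$ is nonzero at $\theta$, then
\eqref{eq:sublevel} is empty near $\theta$. Otherwise the gradients at
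$\theta$ span a space of dimension
\[
 \rho=n-l-\dim A_\theta\ge(n-l-k)/2\ge0.49n.
\]
Let $K$ be its orthogonal complement. Choose $\rho$ elements of
$\mathcal P$ with independent gradients. The corresponding combinations
of the $G_{w_m}$, together with the projection onto $K$, are coordinates
on a fixed neighborhood of $\theta$, with uniform bounds. On
\eqref{eq:sublevel}, the first $\rho$ coordinates are $O(\sigma)$.
This suffices if $\rho\ge3n/5$.

\medskip\noindent\emph{Second derivatives.}
If $\rho<3n/5$, then $\dim K\ge n/3$ and $\dim A_\theta\ge0.38n$. Put
$j'=\lceil0.11n\rceil$. By (G3), there is a $j'$-dimensional subspace
$A'\subset A_\theta$ whose nonzero elements have Hessians of rank
greater than $n/4>2j'$ on $K$. Take a basis of $A'$, and let
$\mathbf G$ be the $\R^{j'}$-valued map formed by the corresponding
combinations of the $G_{w_m}$.

The elements of $A'$ have zero gradient at $\theta$, so the change of
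coordinates does not alter their Hessians on $K$. By compactness, on
each slice where the first $\rho$ coordinates are fixed, the Hessian of
$\xi\cdot\mathbf G$ has its $(2j'+1)$st singular value bounded below.
This holds on a fixed neighborhood of $\theta$, uniformly for $|\xi|=1$
and for late terms of the sequence. By \eqref{eq:stationary}, the image
under $\mathbf G$ of a smooth cutoff on the slice has Fourier transform
$O((1+|\xi|)^{-j'-1/2})$. Its density is therefore bounded, and
$\{|\mathbf G|\lesssim\sigma\}$ has measure $O(\sigma^{j'})$ on the
slice. Thus \eqref{eq:sublevel} has measure $O(\sigma^{\rho+j'})$ near
$\theta$, and $\rho+j'\ge3n/5$.
\end{proof}

\subsection{Surfaces through prescribed points}

The next proof uses semialgebraic selection, as in the work of Katz and
Rogers \cite{KR}. For the facts about semialgebraic sets, see
\cite{BCR}.

\begin{lemma}\label{lem:incidence}
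Let $0<\delta<1$, $\varsigma>0$, and $(u_i,v_i)\in\R^n\times\R$ for
$1\le i\le2J$. Let $\Sigma$ be the set of $z\in Z$ such that
$|\phi(z,u_i)-v_i|\le\delta$ for all $i$, and the matrix with rows
$\partial_z\phi(z,u_i)$ has $J$th singular value at least $\varsigma$.
If $\pi(x,t)=x$, then for every $\epsilon>0$,
\[
 |\pi\Sigma|\lesssim_\epsilon\delta^{-\epsilon}(\delta/\varsigma)^l.
\]
\end{lemma}

\begin{proof}
We may assume that $\varsigma\ge\delta$ and that $\delta$ is small.
Cover $Z$ by $O(\delta^{-\epsilon})$ cubes of side
$\delta^{\epsilon/(2d)}$. On each cube, replace the map
$z\mapsto(\phi(z,u_i)-v_i)_i$ by a Taylor polynomial $\mathbf P$ of
degree $O_\epsilon(1)$, with $C^1$ error at most $\delta/2$. The part of
$\Sigma$ in the cube lies in the set $\Sigma'$ of points of the cube
where $|\mathbf P|\lesssim\delta$ and the $J$th singular value of
$D\mathbf P$ is at least $\varsigma/2$. This set is semialgebraic of
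bounded complexity.

There is a semialgebraic map $x\mapsto z(x)=(x,t(x))\in\Sigma'$ on
$\pi\Sigma'$, again of bounded complexity. It is $C^1$ on an open subset
of full measure. There $|Dz(x)v|\ge|v|$, and the range of $Dz(x)$ has
dimension $d$. This range meets the span of the first $J$ right singular
vectors of $D\mathbf P$ in dimension at least $J+d-2d=l$. Hence
$D(\mathbf P\circ z)$ has $l$ singular values at least $\varsigma/2$,
and one of its $l\times l$ minors is $\gtrsim\varsigma^l$ in absolute
value.

Fix the rows and columns of such a minor, and freeze the other $d-l$
coordinates of $x$. We obtain a semialgebraic map from a subset of
$\R^l$ into a ball of radius $O(\delta)$ in $\R^l$. Each fiber has
$O_\epsilon(1)$ isolated points. By the area formula, the set where this
minor is $\gtrsim\varsigma^l$ has $l$-dimensional measure
$O_\epsilon((\delta/\varsigma)^l)$. Integrate in the frozen coordinates,
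and sum over the minors and the cubes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:critical}}

Take $U\subset B(u^0,r_0/2)$. Let $\epsilon=1/(2N)$, where $N$ is a large
integer, and assume that $\lambda$ is large in terms of $N$. Write
$A\lessapprox A'$ if $A\le C_\epsilon\lambda^{C\epsilon}A'$ with
$C=C(d)$. Fix a measurable selector $t(x)$, and let
\[
 X=\{x\in B:|T^\chi_\lambda1_E(x,t(x))|>\tau\}.
\]
We may assume $|E|>0$. Put
\[
 \Gamma=\lambda\tau^{2/n},\qquad m=\frac{\tau|X|}{\lambda|E|},\qquad
 \tau'=\lambda^{-(n+1)\epsilon}\tau.
\]
Since $p_d=1+2/n$, we must prove that $\Gamma m\lessapprox1$. By
\eqref{eq:trivial}, $m\lesssim1$. We may therefore assume that
$\tau'\ge\lambda^{-n/2}$. In particular, $\Gamma\ge1$.

\medskip\noindent\emph{Two separated caps.}
Put $r_i=\lambda^{-i\epsilon}$, so that $r_N=\lambda^{-1/2}$. Start with
$\chi$ at level zero. Split each cap of level $i$ into
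$O(\lambda^{n\epsilon})$ children, using a partition of unity adapted to
a lattice of balls of radius $r_{i+1}$. The caps of level $i$ have size
$r_i$. The center of a cap is the center of the last ball used.

Fix $x\in X$, and call $|T^{\chi'}_\lambda1_E(x,t(x))|$ the value of the
cap $\chi'$. Suppose that a cap of level $i<N$ has value
$\gtrsim_\epsilon\tau$, and let $\chi_1$ be its child of largest value.
Call a child distant if its center is at least $r_{i+1}/c_0$ from that of
$\chi_1$. If a distant child $\chi_2$ has value at least $\tau'$, we
stop. Otherwise the distant children contribute
$O(\lambda^{-\epsilon}\tau)$, and there are only $O(1)$ other children.
Then $\chi_1$ has value $\gtrsim_\epsilon\tau$, and we continue with it.
The process stops, because caps of level $N$ have value
$O(\lambda^{-n/2})$.

After splitting $X$ into $N$ subsets, we may assume that it always stops
at the same scale $r\ge\lambda^{-1/2}$. For each $x\in X$ we then have
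caps $\chi_1,\chi_2$ of size $r$ and value at least $\tau'$. Their
centers $\omega_1,\omega_2$ satisfy
\[
 r/c_0\le R=|\omega_1-\omega_2|\lesssim\lambda^\epsilon r.
\]
Put $\Lambda=\lambda r^2$, so that $\tau r^{-n}=(\Gamma/\Lambda)^{n/2}$.
Proposition~\ref{prop:L2}, with $\beta=(n-k)/2$, gives
$\tau^2|X|\lessapprox\lambda r^n\Lambda^{-(n-k)/2}|E|$. That is,
\begin{equation}\label{eq:first}
 m\lessapprox\Gamma^{-n/2}\Lambda^{k/2}.
\end{equation}

\medskip\noindent\emph{Counting incidences.}
Put $\delta=\lambda^{\epsilon-1}$. For $x\in X$ and $i=1,2$, let
\[
 F_i=\{(\omega,v):\omega\in\supp\chi_i,\ |v|\le\delta,\
 x+\D_{t(x)}(\omega,\varphi(\omega))+(0,v)\in E\}.
\]
The kernel of $P^{(d)}_\lambda$ is $O(\lambda)$, and its integral over
$|v|>\delta$ is $O_\epsilon(\lambda^{-n})$ in absolute value. Hence
$|F_i|\gtrsim_\epsilon\tau'/\lambda$. Define $\sigma$ by
\[
 \sigma^{3n/5}=c\lambda^{-(2n+2)\epsilon}\tau r^{-n}.
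\]
Let $\dim L<J$. By Lemma~\ref{lem:sublevel}, for at least one $i$, a
uniformly random point of $F_i$ satisfies
$\dist(\gamma(\omega),L)\le\sigma r^2$ with probability at most
\begin{equation}\label{eq:probability}
 C\delta\sigma^{3n/5}R^n/|F_i|\le4^{-J}/2,
\end{equation}
provided that $c=c(\epsilon)$ is small.

Choose $J$ independent random pairs from $F_1\times F_2$, and form the
matrix whose rows are the $2J$ vectors $\gamma(\omega)$. Suppose that its
$J$th singular value is less than $c'\sigma r^2$, with $c'=c'(d)$ small.
Then all rows lie within $\sigma r^2$ of the span of some $J-1$ rows.
This is clear if the rank is less than $J$. Otherwise, take $J-1$ rows
spanning the greatest volume and apply the Cauchy--Binet formula.

There are at most $4^J$ choices of $J-1$ rows. For each choice, at least
one random pair is independent of the chosen rows. Conditioning on those
rows and using \eqref{eq:probability}, we see that the $J$th singular
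value is at least $c'\sigma r^2$ with probability at least $1/2$.

The map from $F_i$ into $E$ is injective and has Jacobian comparable to
one. By \eqref{eq:velocity}, each $x\in X$ therefore belongs to the set
$\pi\Sigma$ of Lemma~\ref{lem:incidence}, with
$\varsigma\asymp\sigma r^2$, for a set of tuples in $E^{2J}$ of measure
$\gtrapprox(\tau/\lambda)^{2J}$. Moreover,
\[
 \varsigma/\delta\gtrapprox\Lambda(\Gamma/\Lambda)^{5/6}\ge\Lambda^{1/6}.
\]
Fubini's theorem and Lemma~\ref{lem:incidence} give
\[
 (\tau/\lambda)^{2J}|X|\lessapprox|E|^{2J}\Lambda^{-l/6}.
\]
Since $|X|\le1$ and $l/J\ge1/102$, it follows that
\begin{equation}\label{eq:second}
 m\lessapprox\Lambda^{-1/1300}.
\end{equation}

\medskip\noindent\emph{Conclusion.}
If $\Lambda\ge\Gamma^{1300}$, then \eqref{eq:second} gives
$\Gamma m\lessapprox1$. If $\Lambda<\Gamma^{1300}$, then \eqref{eq:first}
gives
\[
 \Gamma m\lessapprox\Gamma^{1-n/2+650k}\le1,
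\]
because $n\ge2+1300k$ for large $n$. This completes the proof.

\section{Verification of the geometric conditions}\label{sec:conditions}

\subsection{The finite type condition}

Using local coordinates at each point, we define $\Delta$ on $S\times S$,
up to nonvanishing factors. It vanishes at $(y,y')$ precisely when some
$g_w$ with $w\ne0$ vanishes, together with its differential, at both $y$
and $y'$.

\begin{lemma}\label{lem:finite-type}
For every closed hypersurface, $\Delta$ is not identically zero.
Consequently, {\rm(F)} holds at every point of each closed analytic
hypersurface, and at every point of each $S$ in an open dense set of
closed hypersurfaces.
\end{lemma}

\begin{proof}
Maximize $|y-y'+e|$ over $y,y'\in S$ and $e\in\{-1,1\}^d$, and put
$\xi=y-y'+e$ and $\nu=\xi/|\xi|$. Then $S$ lies in a ball whose boundary
passes through $y$ with outward normal $\nu$. It also lies in a ball
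whose boundary passes through $y'$ with outward normal $-\nu$. So the
second fundamental forms $\mathrm{II}_y$ and $\mathrm{II}_{y'}$, taken
with respect to these normals, are positive definite.

Maximality gives $e_i(y_i-y_i')\ge0$ for all $i$. If $y_i=y_i'$,
changing the sign of $e_i$ would give a second normal direction at $y$.
Hence $\nu_i(y_i-y_i')>0$ for all $i$.

Write $w=(b,a)\in\R^d\times\R^d$ and $v(y)=b+\D_ay$. With the unit
normal, $g_w$ is the normal component of $v$. Suppose that $g_w$ and its
differential vanish at $y$ and $y'$. Then $v(y)$ and $v(y')$ are tangent
vectors. Differentiating $g_w$ along them gives
\[
 \D_a\nu\cdot v(y)=-\mathrm{II}_y(v(y)),\qquad
 -\D_a\nu\cdot v(y')=-\mathrm{II}_{y'}(v(y')).
\]
Adding these identities, we obtain
\[
 \sum_ia_i^2\nu_i(y_i-y_i')+\mathrm{II}_y(v(y))
 +\mathrm{II}_{y'}(v(y'))=0.
\]
All terms are nonnegative, so $a=0$ and $v(y)=0$. Thus $w=0$, and
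$\Delta(y,y')\ne0$.

If $S$ is analytic, then $\Delta$ vanishes to finite order everywhere,
since $S\times S$ is connected. By compactness, the validity of (F) at
all points is an open condition on $S$. It is dense because analytic
hypersurfaces are dense: approximate a defining function by a polynomial.
\end{proof}

\subsection{The rank conditions}

By \eqref{eq:jets}, the remaining conditions depend only on the jet
$(q,H,\Xi)$. Recall that symmetric matrices of corank at least $m$ form
a set of codimension $m(m+1)/2$. For rectangular matrices, a drop of $m$
from the maximal rank has codimension at least $m^2$.

\begin{lemma}\label{lem:codimension}
Condition $(\mathrm R_{1,2})$ holds whenever $H$ is invertible. Each of
the following conditions holds outside a semialgebraic set of jets of
codimension greater than $n$:
\begin{enumerate}[\rm(i)]
\item $(\mathrm R_{1,2})$;
\item $(\mathrm R_{j,n-k})$ with $j=\lfloor n/2\rfloor+1$, if $n>k$;
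\item {\rm(G)}, among jets with all $q_i\ne0$, if $n$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:jets}, the map $w\mapsto(g_w(u^0),\nabla g_w(u^0))$ is onto
unless some $e\ne0$ satisfies $He=0$ and $q_ie_i=0$ for all $i$. If $e$
has $m$ nonzero coordinates, these are $n+m$ conditions, while the
direction of $e$ has $m-1$ parameters. So the exceptional jets have
codimension at least $n+1$.

Assume that the map is onto, and let $N$ be its kernel, so that
$\dim N=d$. For $(\mathrm R_{j,\rho})$ it suffices to find a
$j$-dimensional $W\subset N$ whose nonzero elements have Hessians of
rank at least $\rho$. Indeed, we then take $V$ to be the sum of $W$ and
a complement of $N$.

\medskip\noindent\emph{Proof of {\rm(i)}.}
Taking $b=0$ and $a=-s\one$ gives an element of $N$ with Hessian $-sH$.
This suffices if $\rank H\ge2$, and proves the first assertion of the
lemma. The condition $H=0$ has codimension $n(n+1)/2>n$. The condition
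$\rank H=1$ has codimension $n(n-1)/2\ge n-1$. In that case, fix a
nonzero $b\in\ker H$. Taking $a=0$ and $s=0$ gives an element of $N$
with Hessian $\Xi(b,\cdot,\cdot)$. Two independent symmetric matrices
span a space containing a matrix of rank at least two. So failure
requires $\Xi(b,\cdot,\cdot)\in\R H$, which adds at least two to the
codimension.

\medskip\noindent\emph{Proof of {\rm(ii)}.}
For fixed $b\ne0$, the matrix $\Xi(b,\cdot,\cdot)$ is an arbitrary
symmetric matrix. Letting $(a,b,s)$ vary, we see that outside a set of
codimension at least $k^2/2-2n-1>n$, every Hessian in \eqref{eq:jets}
with $b\ne0$ has rank at least $n-k$. This also gives (G1).

If $b=0$, the Hessian has entries $(\alpha_i+\alpha_m)H_{im}$, where
$\alpha_i=a_i+s/2$. Call $\alpha$ \emph{good} if the $|\alpha_i|$ take at
least $n/2$ distinct nonzero values. The elements of $N$ with $b=0$ and
$\alpha$ not good lie in finitely many subspaces of dimension at most
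$\lceil n/2\rceil$. Choose $W\subset N$ of dimension
$\lfloor n/2\rfloor+1$ meeting each of these only at zero.

It remains to treat good $\alpha$. Place first a set of at least $n/2$
indices on which the $|\alpha_i|$ are distinct and nonzero. The Hessian
becomes
\[
 \begin{pmatrix}A_1&A_2^{\mathsf T}\\A_2&A_3\end{pmatrix}.
\]
As $H$ varies with $A_3$ fixed, $A_1$ is an arbitrary symmetric matrix.
Independently, $A_2$ is arbitrary except for at most one forced zero in
each row.

Let $Y=\{v:A_2v\in\operatorname{range}A_3\}$, and let $A_3^+$ be the
Moore--Penrose inverse. If $(v,v')$ is in the kernel of the Hessian,
then $v\in Y$, and $v$ is in the radical of the form
$(A_1-A_2^{\mathsf T}A_3^+A_2)|_Y$. If also $v=0$, then
$A_2^{\mathsf T}v'=0$. So corank greater than $k$ forces either
$\dim\ker A_2^{\mathsf T}>k/2$ or corank greater than $k/2$ for this form.
Since $A_2$ has no more rows than columns, each alternative has
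codimension at least $k^2/8$ among all $(A_1,A_2)$. The forced zeros
reduce this by at most $n/2$, and varying $\alpha$ reduces it by at most
$n$. Finally, $k^2/8-3n/2>n$.

\medskip\noindent\emph{Proof of {\rm(iii)}.}
Fix $q$ and $H$. Then $Q_b-\Xi(b,\cdot,\cdot)$ is independent of $\Xi$.
If (G2) fails, then $Q_be=0$ for some $e\ne0$ and all $b$ in a subspace
of dimension $k+1$. This prescribes the symmetric matrix
$\Xi(e,\cdot,\cdot)$ on that subspace, which imposes
$(k+1)n-k(k+1)/2$ conditions. The subspace has $(k+1)(n-k-1)$ parameters
and $e$ has $n$. So the codimension is at least $(k+1)(k+2)/2-n>n$.

If (G3) fails, there are independent vectors $b_1,\ldots,b_{k+1}$ and a
subspace $K'$ of dimension $\lceil n/3\rceil-k-1$, meeting their span
only at zero, such that $\rank Q_{b_i}|_{K'}\le n/4$ for all $i$. As
$\Xi$ varies, the forms $\Xi(b_i,\cdot,\cdot)|_{K'}$ are arbitrary and
independent. Each $Q_{b_i}|_{K'}$ has corank at least $n/20$, so these
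conditions have codimension at least $(k+1)n^2/800$. The choice of $K'$
and the $b_i$ has at most $2n^2$ parameters. The difference exceeds $n$
for large $n$.
\end{proof}

The closures of these exceptional sets are finite unions of submanifolds
of codimension greater than $n$. By Thom's jet transversality theorem
\cite[Chapter~II]{GG}, the graph functions whose jets avoid them on a
given compact set form an open dense set. Condition
$(\mathrm R_{j,\rho})$ is open and independent of the chart. Hence (i)
and (ii) hold at all points of every $S$ in an open dense set of closed
hypersurfaces.

\section{The global theorems and sharpness}\label{sec:global}

\subsection{Sufficiency}

By compactness and a partition of unity, each measure under
consideration is a finite sum of measures as in Lemma~\ref{lem:global},
after permuting coordinates. The case $p=\infty$ is trivial.

For Theorem~\ref{thm:generic}, Section~\ref{sec:conditions} gives an
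open dense set on which (F) and $(\mathrm R_{1,2})$ hold everywhere.
Corollary~\ref{cor:decay}(b) gives the range $p>2$. If $n-k>2$, we also
use Lemma~\ref{lem:codimension}(ii) and Corollary~\ref{cor:decay}(c),
with $\beta=(n-k)/2$.

Theorem~\ref{thm:analytic} follows from Lemma~\ref{lem:finite-type}, the
first assertion of Lemma~\ref{lem:codimension}, and
Corollary~\ref{cor:decay}(a),(b). The bound in Theorem~\ref{thm:sharp}
follows from Lemma~\ref{lem:codimension}(ii),(iii) and
Corollary~\ref{cor:decay}(d).

\subsection{Necessity}

We adapt the example of \cite[Appendix~A]{HZ}, in the form used in
\cite[Section~6.2]{LLO}. Each test function below is an increasing limit
of nonnegative functions in $C_c^\infty$, so it may be used to disprove
boundedness. For a smooth normal field $\nu$, put
\[
 \mathcal G(y,s)=s\,(y_1\nu_1(y),\ldots,y_d\nu_d(y)).
\]

\begin{proposition}\label{prop:necessity}
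Suppose that $\mu$ has a positive continuous density near a point $y^0$
of a smooth hypersurface $S$. If every $\nu_i(y^0)$ is nonzero and
$\mathcal G$ is a local diffeomorphism at $(y^0,1)$, then $M_\mu$ is
unbounded on $L^p$ for $1\le p\le p_d$.
\end{proposition}

\begin{proof}
Let $e$ be the vector of signs of $\nu(y^0)$. For $(y,s)$ near $(y^0,1)$,
put $t_i=s|\nu_i(y)|$ and $x=-\D_ty$. These points $x$ fill an open set.
The surface $x+\D_tS$ passes through the origin with normal $e$.

Let $v_\perp$ be the component of $v$ orthogonal to $e$, and put
\[
 \varrho(v)=\bigl(|v_\perp|^4+(v\cdot e)^2\bigr)^{1/4},\qquad
 f=\frac{\varrho^{-n}}{\log(1/\varrho)}\,1_{\{0<\varrho<1/2\}}.
\]
Since $|\{\varrho<r\}|=cr^{n+2}$, we have $f\in L^p$ for $p\le p_d$. On
each of the surfaces above, $\varrho\asymp|v_\perp|$ near the origin. So
the average of $f$ diverges like $\int_0dr/(r\log(1/r))$.
\end{proof}

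Let $S$ be closed, and let $\alpha\in(0,\infty)^d$. At a point of $S$
maximizing $\prod_i|y_i|^{\alpha_i}$, the vector $(y_i\nu_i)_i$ is
parallel to $\alpha$. Hence $\mathcal G(S\times\R)$ contains
$(0,\infty)^d$. By Sard's theorem, $\mathcal G$ has a regular value
there, and Proposition~\ref{prop:necessity} applies after rescaling
$\nu$. This completes the proof of Theorem~\ref{thm:generic}.

For a graph, the Jacobian of $\mathcal G$ at $s=1$ is a polynomial in
$(\omega,\varphi,\nabla\varphi,\nabla^2\varphi)$, and it is nonzero by
the preceding paragraph. The $\varphi$ for which this Jacobian vanishes
to finite order everywhere on $\Omega$ form an open set. That set is
dense, since it contains a generic quadratic perturbation of any
polynomial. For $\varphi\in\mathcal O$ in this set,
Proposition~\ref{prop:necessity} applies at some point where $\chi>0$.
This completes the proof of Theorem~\ref{thm:sharp}.

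\subsection{Proof of Theorem~\ref{thm:examples}}

We transfer a planar Nikodym set to $\R^d$. The mechanism is that one
surface can be used for many centers $x$. For curves in the plane, this
mechanism appears in \cite{CGY,CCG}.

By scaling, we may work with the sphere $|y|^2=d$. Consider, near
$-\one$,
\[
 \Sigma=\Big\{y:\prod_{i=1}^d(2+y_i)=1\Big\}.
\]
The function
\[
 F_1(y)=-2\sum_i\log(2+y_i)-(|y|^2-d)
\]
vanishes to third order at $-\one$. Let $\zeta\in C_c^\infty(\R^d)$ equal
one near zero, and put
\[
 F(y)=|y|^2-d+\zeta\bigl((y+\one)/\varepsilon\bigr)F_1(y),
 \qquad S=\{F=0\}.
\]
The perturbation is $O(\varepsilon)$ in $C^2$. So, for small
$\varepsilon$, $S$ is convex, has positive curvature, and is $C^2$-close
to the sphere. It agrees with $\Sigma$ near $-\one$.

Put $x^0=(0,2,\ldots,2)$ and $y^0=x^0-\one$, and define
\[
 s(y)=\prod_{i\ge2}y_i^{-1},\qquad\Phi(y)=(s(y),y_1),\qquad
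 q(x)=2\prod_{i\ge2}(2/x_i).
\]
For $x$ near $x^0$ and $m$ near $1$, take $t_1=mq(x)/2$ and $t_i=x_i/2$
for $i\ge2$. Then $t$ is near $\one$, and the equation of $x+\D_t\Sigma$
near $y^0$ is
\begin{equation}\label{eq:line}
 y_1=x_1+m\bigl(s(y)-q(x)\bigr).
\end{equation}
This is the preimage under $\Phi$ of the line of slope $m$ through
$(q(x),x_1)$. Both $\Phi$ and $x\mapsto(q(x),x_1)$ are submersions.
Note that $s(y^0)=1$, whereas $q(x^0)=2$.

\medskip\noindent\emph{Proof of {\rm(i)}.}
There is a null set $\mathcal N\subset\R^2$ such that every point of the
plane lies on a line which, apart from that point, is contained in
$\mathcal N$; see \cite{Fa}. Fix a small ball $B'$ about $y^0$. After a
rigid motion of $\mathcal N$, there is a set $Y$ of positive outer
measure, as close to $(2,0)$ as we wish, whose lines have slopes as close
to $1$ as we wish.

For an open set $O\supset\mathcal N$, let $f$ be the indicator of
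$B'\cap\Phi^{-1}(O)$. If $x$ is near $x^0$ and $(q(x),x_1)\in Y$, then
\eqref{eq:line} gives $t$ such that $f=1$ on $(x+\D_tS)\cap B'$. Hence
$M_Sf\gtrsim1$ on a fixed set of positive outer measure. Since
$\|f\|_p\to0$ as $|O|\to0$, $M_S$ is unbounded for every $p<\infty$.

\medskip\noindent\emph{Proof of {\rm(ii)}.}
Fix $N\ge3$. Approximate $F$ in $C^N(B(0,2\sqrt d))$ by a polynomial, and
correct it to have the same Taylor polynomial of order $N$ at $-\one$.
Its zero set $S_N$ in this ball is analytic, convex, positively curved,
and $C^2$-close to the sphere. Within distance $O(r)$ of $-\one$, the
distance between $S_N$ and $\Sigma$ is $O(r^N)$.

Let $Y_r=\Phi^{-1}(1,-1)\cap B(y^0,r)$, which has dimension $d-2$. For
$|x-x^0|<r$, choose $m=1+O(r)$ so that the line \eqref{eq:line} passes
through $(1,-1)$. Then $x+\D_t\Sigma$ contains $Y_r$, and $x+\D_tS_N$
passes within $O(r^N)$ of each point of $Y_r$. If $f$ is the indicator
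of the open $Cr^N$-neighborhood of $Y_r$, then
\[
 \|f\|_p^p\lesssim r^{2N+d-2},\qquad
 M_{S_N}f\gtrsim r^{N+d-2}\quad\text{on }B(x^0,r).
\]
Letting $r\to0$ shows that boundedness requires
$p\ge(2N-2)/(N+d-2)$. This tends to $2$ as $N\to\infty$, which proves
(ii).

\begin{thebibliography}{99}

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy,
\emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Bo} J.~Bourgain, \emph{Averages in the plane over convex curves
and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory
integral operators based on multilinear estimates}, Geom. Funct. Anal.
\textbf{21} (2011), 1239--1295.

\bibitem{CCG} A.~Chang, M.~Chen, S.~Guo, M.~Shen, T.~Yang, and J.~Zahl,
\emph{On planar Nikodym-type sets}, arXiv:2609.39217.

\bibitem{Ch} M.~Chen, \emph{Sharp $L^p$ estimates for the strong
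spherical maximal operator}, arXiv:2609.32421.

\bibitem{CGY} M.~Chen, S.~Guo, and T.~Yang, \emph{A multi-parameter
cinematic curvature}, arXiv:2306.01606.

\bibitem{Fa} K.~J.~Falconer, \emph{Sets with prescribed projections and
Nikodym sets}, Proc. London Math. Soc. \textbf{53} (1986), 48--64.

\bibitem{GG} M.~Golubitsky and V.~Guillemin, \emph{Stable Mappings and
Their Singularities}, Springer, 1973.

\bibitem{Gr} A.~Greenleaf, \emph{Principal curvature and harmonic
analysis}, Indiana Univ. Math. J. \textbf{30} (1981), 519--537.

\bibitem{HZ} J.~Hickman and J.~Zahl, \emph{Improved $L^p$ bounds for the
strong spherical maximal operator}, arXiv:2502.02795.

\bibitem{KR} N.~H.~Katz and K.~M.~Rogers, \emph{On the polynomial Wolff
axioms}, Geom. Funct. Anal. \textbf{28} (2018), 1706--1716.

\bibitem{Ka} R.~Kaufman, \emph{On Hausdorff dimension of projections},
Mathematika \textbf{15} (1968), 153--155.

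\bibitem{KW} L.~Kolasa and T.~Wolff, \emph{On some variants of the Kakeya
problem}, Pacific J. Math. \textbf{190} (1999), 111--154.

\bibitem{LLO1} J.~Lee, S.~Lee, and S.~Oh, \emph{The elliptic maximal
function}, arXiv:2305.16221.

\bibitem{LLO2} J.~Lee, S.~Lee, and S.~Oh, \emph{$L^p$ bound on the strong
spherical maximal function}, Proc. Amer. Math. Soc. (2025).

\bibitem{LLO} J.~B.~Lee, S.~Lee, and J.~Oh, \emph{The strong $\ell^r$
spherical maximal function}, arXiv:2610.04968.

\bibitem{SS} C.~D.~Sogge and E.~M.~Stein, \emph{Averages of functions
over hypersurfaces in $\R^n$}, Invent. Math. \textbf{82} (1985),
543--556.

\bibitem{St76} E.~M.~Stein, \emph{Maximal functions. I. Spherical means},
Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{St93} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton
University Press, 1993.

\bibitem{Wo} T.~Wolff, \emph{An improved bound for Kakeya type maximal
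functions}, Rev. Mat. Iberoamericana \textbf{11} (1995), 651--674.

\bibitem{Za} J.~Zahl, \emph{On maximal functions associated to families
of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
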